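# Uniform stability of the Gagliardo–Nirenberg and Caffarelli–Kohn–Nirenberg inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a stability estimate in the gradient norm for the Del Pino–Dolbeault inequalities and their Caffarelli–Kohn–Nirenberg extensions. It holds on the whole closed symmetry range, for critical and subcritical exponents, with no sign, moment or tail assumption. In dimensions $d\ge3$ it determines the best quadratic stability constant up to an absolute factor, uniformly in the dimension, the exponent and the weights. We also justify the parabolic carré du champ method for the weighted fast diffusion equation and settle a conjecture of Bonforte, Dolbeault, Nazaret and Simonov.

## 1. Introduction

### 1.1. The inequalities

Let $d\ge2$ and $\|f\|_{q,\gamma}^q=\int_{\mathbb R^d}|f|^q|x|^{-\gamma}dx$. We study the inequalities
$$\|f\|_{2p,\gamma}\le \mathsf C\,\|\nabla f\|_{2,\beta}^{\theta}\,\|f\|_{p+1,\gamma}^{1-\theta},\tag{1}$$
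where $\mathsf C$ is optimal and $\theta$ is fixed by scaling. Define $\alpha$, $n$ and $\eta>0$ by
$$\alpha=1+\frac{\beta-\gamma}2,\qquad n=\frac{d-\gamma}{\alpha},\qquad \eta(\eta+n-2)=\frac{d-1}{\alpha^2}.$$
Throughout, $1<p<\infty$, $p\le p_\star=n/(n-2)$, and we are in one of two cases:

- *unweighted:* $\beta=\gamma=0$, so that $n=d$ and $\alpha=\eta=1$;
- *weighted:* $(\beta,\gamma)\ne(0,0)$, $\alpha>0$, $n\ge d$, $n>2$ and $\eta\ge1$.

The condition $\eta\ge1$ reads $\alpha^2\le\alpha_{FS}^2:=\frac{d-1}{n-1}$. Equality defines the Felli–Schneider curve, beyond which symmetry breaks [FS, BDMN].

Let $\mathcal H$ be the completion of $C_c^\infty(\mathbb R^d\setminus\{0\})$ for $\|\nabla f\|_{2,\beta}+\|f\|_{p+1,\gamma}$, with the second term omitted if $p=p_\star$. By [DD, DEL1, DELM], the optimizers of (1) form the set $\mathcal M$ of multiples and dilates of
$$g=(1+|x|^{2\alpha})^{-1/(p-1)},$$
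together with their translates in the unweighted case. For real $f\in\mathcal H\setminus\{0\}$ put
$$\delta(f)=\frac{\mathsf C\|\nabla f\|_{2,\beta}^{\theta}\|f\|_{p+1,\gamma}^{1-\theta}}{\|f\|_{2p,\gamma}}-1,\qquad \operatorname{dist}(f)=\inf_{\tilde g\in\mathcal M}\frac{\|\nabla (f-\tilde g)\|_{2,\beta}}{\|\nabla f\|_{2,\beta}}\le1 .$$

### 1.2. Previous results

*Critical exponent $p=p_\star$.* For Sobolev's inequality, Bianchi and Egnell [BE] proved $\delta\ge c\operatorname{dist}^2$ by compactness. Dolbeault, Esteban, Figalli, Frank and Loss [DEFFL] obtained an explicit constant of the optimal order $1/d$.

With weights, compactness gives quadratic stability for $\eta>1$ (Wei and Wu [WW]) and quartic stability for $\eta=1$ (Frank and Peteranderl [FP]). Li and Wei [LW] recently found the optimal orders $d^{-1}$, $d^{-2}$ and $d^{-3}$ in three regimes as $d\to\infty$. Their constants depend on the weights.

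*Subcritical exponents.* Without weights, Carlen and Figalli [CF], Seuffert [S] and Nguyen [N] obtained stability results from Bianchi–Egnell inequalities in higher dimension. The constructive results of Dolbeault and Toscani [DT] and of Bonforte, Dolbeault, Nazaret and Simonov [BDNS1] require moment or tail bounds. With weights, I know of no stability estimate valid on all of $\mathcal H$.

*The flow.* With weights, the parabolic carré du champ computation has remained formal [DEL2, BDNS2], except for the linear flow of the logarithmic case [DZ]. An improved decay rate of the entropy, valid after a delay, is proved in [BDNS2]. Section 5 of that paper conjectures that no delay is needed.

### 1.3. New results

Set
$$\lambda=\begin{cases}1&\text{unweighted case},\\ \min\{1,\eta-1\}&\text{weighted case},\end{cases}\qquad\qquad \tau=\frac1{d-1}-\frac1{n-1}.$$

**Theorem 1.** *For every $p_0\ge2$ there is a computable $c>0$, depending only on $p_0$, such that for all the above parameters with $p\le p_0$ and all $f\in\mathcal H\setminus\{0\}$,*
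$$\delta(f)\ \ge\ c\,(p-1)\Big(\lambda\operatorname{dist}(f)^2+\tau\operatorname{dist}(f)^4\Big).$$
*Conversely, $\inf_{f\notin\mathcal M}\delta(f)/\operatorname{dist}(f)^2\le4(p-1)\lambda$. In the weighted case with $\eta=1$, the power $4$ cannot be lowered.*

If $d\ge3$, then $p\le3$, so **$c$ is an absolute constant**. For $p=p_\star$ the theorem contains the order $1/d$ of [DEFFL] and the three orders of [LW]. In that case the quartic coefficient $(p-1)\tau$ also matches the upper bound in [LW, Theorem 1.3].

"Computable" means that each constant comes from finitely many explicit inequalities, never from compactness. I have not evaluated the constants numerically.

To describe the flow, we use the coordinates $r=|x|^\alpha$, $\omega=x/|x|$. From now on
$$|\nabla f|^2=f_r^2+\frac{|\nabla_\omega f|^2}{\alpha^2r^2},\qquad L=\partial_r^2+\frac{n-1}r\partial_r+\frac{\Delta_\omega}{\alpha^2r^2},\qquad d\mu=\text{const}\cdot r^{n-1}dr\,d\omega .$$
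Divergences are taken with respect to $\mu$. Up to constant factors, the three norms in (1) become norms with respect to $\mu$. Put
$$N=\frac{2p}{p-1}\ge n,\qquad m=1-\frac1N,\qquad w=1+r^2,\qquad B=g^{2p}=w^{-N},$$
$$k=2(N-n),\qquad D=n+k,$$
and normalize $\mu$ by $\int B\,d\mu=1$. Note that $k=0$ exactly when $p=p_\star$.

The fast diffusion equation in self-similar variables is
$$v_t=-\operatorname{div}\big(v\nabla(P-w)\big),\qquad P=v^{-1/N}.\tag{2}$$
This is the equation of [BDNS2] with time multiplied by $\alpha^2$. The entropy, the Fisher information and the tail constant are
$$\mathcal F[v]=\int\Big(w(v-B)-\frac{v^m-B^m}m\Big)d\mu,\qquad \mathcal I[v]=\int v|\nabla(P-w)|^2d\mu,$$
$$A[v]=\sup_{R>0}R^D\int_{r>R}v\,d\mu .$$

**Theorem 2.** *Let $v_0=f^{2p}$, with $0\le f\in\mathcal H$, have unit mass and satisfy $\int wv_0\,d\mu<\infty$. Then the solution of (2) satisfies $\mathcal I[v(t)]\le e^{-4t}\mathcal I[v_0]$ for all $t\geq0$.*

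**Theorem 3.** *Consider the weighted case with $\eta>1$, $p<p_\star$ and $p\le p_0$. If $v_0\ge0$ has unit mass and $A[v_0]<\infty$, then*
$$\mathcal F[v(t)]\le e^{-(4+\zeta)t}\mathcal F[v_0]\quad\text{for all }t\ge0,\qquad \zeta=\frac{c\,\lambda}{N\,(1+A[v_0]^{2/D})}.$$
*Here $c>0$ is computable and depends only on $p_0$ and a lower bound for $k/N$. If moreover $v_0^{1/(2p)}\in\mathcal H$, then $\mathcal I[v_0]\ge(4+\zeta)\mathcal F[v_0]$. For $p=p_\star$, the decay estimate fails for every $\zeta>0$.*

This settles the conjecture of [BDNS2], whose parameter range is empty for $d=1$. The endpoint $p=p_\star$ is formally allowed there, but must be excluded.

**Method.** Two ideas come from [DEFFL]: truncating the perturbation, and crossing the boundary of a neighbourhood of $\mathcal M$ along a monotone path. A splitting of the angular energy like ours appears for $n=d$ in [LW].

Three further ingredients are needed. A barrier argument gives regularity of the flow at the origin. A local estimate is uniform as $p\to1$ and as $p\to p_\star$. Finally, the quartic term is extracted from the dissipation of the flow.

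## 2. Preliminaries

Unless stated otherwise, $c,C>0$ depend only on $p_0$. We often use $N-2=N/p\ge cN$ and $N\le D\le2N-2$.

Let $d\nu=B\,d\mu$. Under $\nu$, the variable $y=r^2/w$ has the law $\mathrm{Beta}(n/2,D/2)$. In particular
$$\bar w:=\int w\,d\nu=\frac{2(N-1)}{D-2}\le C,\qquad \int|\nabla g|^2d\mu=\frac{n(N-2)^2}{D-2}.$$
Define
$$X[f]=\frac{\int|\nabla f|^2d\mu}{\int|\nabla g|^2d\mu},\qquad Y[f]=\frac1{\bar w}\int|f|^{p+1}d\mu,\qquad J=X^{n/D}Y^{k/D}.$$
For $b>0$ let
$$E_b[f]=\frac1{N-2}\int|\nabla f|^2d\mu+\frac{kb}{p+1}\int|f|^{p+1}d\mu=\frac{E_*}D\,(nX+kbY),$$
where $E_*=\frac{D(N-2)}{D-2}\in[N-1,N]$. Terms containing $Y$ are omitted if $k=0$.

With $M=\int|f|^{2p}d\mu$, the AM–GM inequality and (1) give
$$E_b[f]\ge E_*b^{k/D}J[f]\ge E_*b^{k/D}M^{1-2/D}.\tag{3}$$
Applying (3) with $2b$ and using $2^{-n/D}\ge1-n/D$, we also get
$$\frac n{2D}X[f]\le\frac{E_b[f]}{E_*}-\Big(1-\frac nD\Big)b^{k/D}M^{1-2/D}.\tag{4}$$
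If $M=1$, then $1+\delta(f)=J[f]^{E_*/(2N)}$, and this exponent lies in $[\frac14,\frac12]$. If $k>0$, a mass-preserving dilation achieves $X=Y$, and then $E_1=E_*J$.

Write
$$\|h\|^2=\int h^2d\nu,\qquad \|h\|_w^2=\int wh^2d\nu,\qquad \mathcal E(h)=\int w^2|\nabla h|^2d\nu .$$
Call $u$ *admissible* if it is bounded, locally Lipschitz on $\{r>0\}$, and $\mathcal E(u)<\infty$. Since $n\ge2$ and $D>2$, cutoffs at $0$ and $\infty$ show that $gu\in\mathcal H$, and they justify our integrations by parts for such functions. From $-Lg=(N-2)(Ng^{2p-1}-\frac k2g^p)$ we obtain
$$\int|\nabla(gu)|^2d\mu=\mathcal E(u)+(N-2)\int\Big(N-\frac k2w\Big)u^2d\nu.\tag{5}$$

We use the following standard facts [BDMN, BS1, BS2].

- Equation (2) is well posed for nonnegative $L^1(\mu)$ data. Solutions are continuous in $L^1$ and conserve mass. For two solutions, $\int(v-\tilde v)_+d\mu$ is nonincreasing.
- Bounded weak solutions of $U_t=\operatorname{div}(a\nabla U)$, with $a$ between two positive constants, are locally Hölder continuous, including at $r=0$.

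Equation (2) has the explicit solutions
$$P=a_0(t)+a_1(t)r^2,\qquad a_0'=\tfrac{2n}Na_0(a_1-1),\qquad a_1'=\tfrac{2D}Na_1(1-a_1).\tag{6}$$

A *regular datum* is a density of unit mass whose pressure $P$ is smooth, positive, constant near $0$, and a multiple of $r^2$ near $\infty$. The corresponding solution of (2) is a *regular solution*.

Every $0\le f\in\mathcal H$ with $\int f^{2p}d\mu=1$ is a limit in $\mathcal H$ of functions $v_j^{1/(2p)}$ with $v_j$ regular. To see this, approximate $f$ from below by functions with compact support in $\{r>0\}$, mollify, add a small multiple of one fixed regular profile, and normalize.

The same construction approximates any density $v\in L^1(w\,d\mu)$ of unit mass in that space, with $\limsup A[v_j]\le A[v]$. When both statements apply, the two convergences hold simultaneously.

## 3. The carré du champ

Write $v(t,r,\omega)=e^{2nt}U(s,e^{2t}r,\omega)$ with $ds/dt=e^{2Dt/N}$ and $s(0)=0$. Renaming $s$ as $t$, the function $U$ and its pressure $P=U^{-1/N}$ satisfy
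$$U_t=\tfrac1{N-1}LU^m,\qquad P_t=\tfrac1NPLP-|\nabla P|^2.\tag{7}$$

**Lemma 4.** *For a regular datum, on every bounded time interval, $P$ is comparable to $w$. For all $j\ge1$ and $\sigma<1$,*
$$|\nabla^jP|=O(r^{2-j})\quad(r\to\infty),\qquad|\nabla^jP|=O(r^{\sigma-j})\quad(r\to0).$$

*Proof.* Constants in this proof may depend on all the data. Comparison with (6) gives $P\asymp w$.

For large $R$, the functions $R^{-2}P(t,Rr,\omega)$ solve (7) on a fixed annulus. They are uniformly bounded above and below there, and have the same smooth initial value. Interior parabolic estimates [LSU] give the bounds at infinity.

Choose $r_0$ so that the datum is constant on $\{r\le r_0\}$, and extend the solution there by this constant for $t<0$. Hölder continuity, and interior estimates on parabolic cylinders of size $r$, give the bounds at $0$ for all $j$ and *some* $\sigma\in(0,1)$. We show that they then hold for every exponent below $\min\{2\sigma,1\}$. Iterating proves the lemma.

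Fix $\sigma<s<\min\{2\sigma,1\}$ and put $a(t)=P(t,0)/N$. Then
$$P_t-aLP=F:=\tfrac1N\big(P-P(t,0)\big)LP-|\nabla P|^2,\qquad|\nabla F|\le Cr^{2\sigma-3}.$$

*Angular oscillation.* For a unit vector $e$, let $z$ be the difference between $P$ and its reflection across $e^\perp$. On the half ball $\{r<r_0,\ \omega\cdot e>0\}$,
$$|z_t-aLz|\le Cr^{2\sigma-2}\,\omega\cdot e.$$
The function $z$ is continuous, vanishes at $t=0$ and on the flat boundary, and is $O(\omega\cdot e)$ at $r=r_0$. Since $s<1\le\eta$,
$$-L(r^s\omega\cdot e)=(\eta-s)(\eta+s+n-2)\,r^{s-2}\,\omega\cdot e$$
has a positive coefficient. The maximum principle gives $|z|\le Cr^s\omega\cdot e$, uniformly in $e$. Hence $P$ oscillates by $O(r^s)$ on the sphere of radius $r$.

*Spherical mean.* Now let $z$ be the $r$-derivative of the spherical mean of $P$. It vanishes at $t=0$, is $O(r^{\sigma-1})$, and satisfies
$$z_t-a\Big(z_{rr}+\frac{n-1}rz_r-\frac{n-1}{r^2}z\Big)=O(r^{2\sigma-3}).$$
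The operator in parentheses maps $r^q$ to $(q-1)(q+n-1)r^{q-2}$. Thus $Cr^{s-1}+\varepsilon r^{-1}$ is a barrier for $\pm z$. Letting $\varepsilon\to0$ gives $|z|\le Cr^{s-1}$.

Together these bounds give $|P-P(t,0)|\le Cr^s$. Interpolating on dyadic annuli with the known bounds for derivatives of high order gives the claim for every exponent below $s$. ∎

Let $\Gamma_2(P)=\frac12L|\nabla P|^2-\nabla P\cdot\nabla LP$. For $v=P^{-N}$ set
$$\mathcal K[v]=\int v^m\Big(\Gamma_2(P)-\frac1n(LP)^2\Big)d\mu .$$
The next lemma is the estimate of [DEL1, DELM], with an explicit remainder.

**Lemma 5.** *Along regular solutions,*
$$\mathcal K[v]\ge\frac{\tau(N-1)^2}{12\alpha^4}\int v^m\frac{|\nabla_\omega P|^4}{r^4P^2}\,d\mu .$$

*Proof.* Let $j=d-1$, and let $H$ be the Hessian of $P$ on the unit sphere. Bochner's formula in polar coordinates reads
$$\Gamma_2(P)-\frac{(LP)^2}n=\frac{n-1}n\Big(P_{rr}-\frac{P_r}r-\frac{\Delta_\omega P}{(n-1)\alpha^2r^2}\Big)^2+\frac2{\alpha^2}\Big|\nabla_\omega\partial_r\frac Pr\Big|^2+\frac{\mathsf k}{\alpha^4r^4},$$
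$$\mathsf k=|H|^2-\frac{(\Delta_\omega P)^2}{n-1}+\big(j-1-(n-2)\alpha^2\big)|\nabla_\omega P|^2 .$$
Let $H^\circ$ be the traceless part of $H$. Since $\alpha\le\alpha_{FS}$ and $j\tau\le1$,
$$\mathsf k\ge\tau\big(j|H^\circ|^2+(\Delta_\omega P)^2-j|\nabla_\omega P|^2\big).$$

Put $a=N-1$ and $\xi=|\nabla_\omega P|^2/P$. Let $\langle\cdot\rangle$ denote integration over the sphere against $P^{-a}=v^m$. The spectral gap inequality $\int(\Delta_\omega\phi)^2\ge j\int|\nabla_\omega\phi|^2$, applied with $\nabla_\omega\phi=P^{-a/2}\nabla_\omega P$, gives
$$\big\langle(\Delta_\omega P)^2-j|\nabla_\omega P|^2\big\rangle\ge\big\langle a\xi\Delta_\omega P-\tfrac{a^2}4\xi^2\big\rangle .$$
Integrating the divergence of $P^{-a}\xi\nabla_\omega P$ gives
$$\tfrac{j+2}j\langle\xi\Delta_\omega P\rangle=\big\langle(a+1)\xi^2-2H^\circ(\nabla_\omega P,\nabla_\omega P)/P\big\rangle .$$
The last term is at most $2\sqrt{(j-1)/j}\,|H^\circ|\,\xi$ in absolute value. Completing the square in $|H^\circ|$ yields
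$$\langle\mathsf k\rangle\ge\tau a^2\Big(\frac j{j+2}-\frac14-\frac{j-1}{(j+2)^2}\Big)\langle\xi^2\rangle=\frac{3\tau a^2j^2}{4(j+2)^2}\langle\xi^2\rangle\ge\frac{\tau a^2}{12}\langle\xi^2\rangle.\qquad∎$$

**Lemma 6.** *Along a regular solution, with $f=v^{1/(2p)}$,*
$$\frac d{dt}E_1[f]\le-\frac{\mathcal K[v]}{p+1},\qquad E_*\frac d{dt}J[f]\le-\frac{J[f]}{X[f]}\,\frac{\mathcal K[v]}{p+1}.\tag{8}$$
*Moreover,*
$$\mathcal F'=-\mathcal I,\qquad \mathcal I-4\mathcal F=\tfrac4{N-2}\big(E_1[f]-E_*\big).\tag{9}$$

*Proof.* First consider (7), with $I=\int U|\nabla P|^2d\mu$ and $S=\int U^md\mu$.

By Lemma 4, all boundary terms below are $O(r^{2-D})$ at infinity and $O(r^{n+2\sigma-4})$ at $0$. In the weighted case $n>2$, so they vanish once $\sigma$ is close to $1$. In the unweighted case the solution is smooth at $0$. The same bounds justify differentiation under the integral sign.

Using $U\nabla P=-\nabla U^m/(N-1)$, we find $S'=mI$, $\int U^mLP\,d\mu=(N-1)I$, and
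$$\begin{aligned}I'&=\frac2N\int U\nabla P\cdot\nabla(PLP)\,d\mu-\frac1{N-1}\int U^mL|\nabla P|^2d\mu\\&=-\frac2{N-1}\int U^m\Big(\Gamma_2(P)-\frac{(LP)^2}N\Big)d\mu\ \le\ -\frac{2\mathcal K}{N-1}-\frac{km}n\frac{I^2}S.\end{aligned}$$
The last step is the Cauchy–Schwarz inequality.

Along (2), the dilation adds $\frac{2k}NI$ to $I'$ and $-\frac{2n}NS$ to $S'$. Therefore
$$\Big(I+\frac{2kS}{N-1}\Big)'\le-\frac{2\mathcal K}{N-1}-\frac{km}{nS}\Big(I-\frac{2nS}{N-1}\Big)^2,\qquad\big(\log (IS^{k/n})\big)'\le-\frac{2\mathcal K}{(N-1)I}.$$
Since $E_1=\frac{N-2}4\big(I+\frac{2kS}{N-1}\big)$, $I=\frac{4n}{D-2}X$ and $S=\bar wY$, this is (8).

One integration by parts gives $\mathcal F'=-\mathcal I$. Expanding the square in $\mathcal I$ and using $\int v\,rP_r\,d\mu=\frac{nS}{N-1}$ gives the second identity in (9). ∎

**Proof of Theorem 2.** For regular solutions, Lemmas 5 and 6 give $\mathcal I'+4\mathcal I=(\mathcal I-4\mathcal F)'\le0$. In general, approximate the datum as in Section 2 and use the $L^1$ contraction. The formula
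$$\mathcal I[v]=\int\Big|\frac2{N-2}\nabla v^{1/(2p)}+\sqrt v\,\nabla w\Big|^2d\mu$$
shows that $\mathcal I$ converges along the approximating data and is lower semicontinuous in $L^1$. ∎

By (3) and (9), $\mathcal F[v(t)]\to0$ along regular solutions. Hence $v(t)\to B$ locally in measure. Since mass is conserved, the convergence also holds in $L^1$.

## 4. The second variation

We distinguish two regimes. The number $\kappa_0\le1/p_0$, depending only on $p_0$, will be fixed in the proof of Proposition 8.

- **Regime A:** $k/N\ge\kappa$ for a given $\kappa>0$. In this regime constants may also depend on $\kappa$.
- **Regime B:** $k/N\le\kappa_0$. Then $k\le n$ and $n-2\ge(N-2)/2$.

Let $\mathcal Z_1=\operatorname{span}\{r^\eta\omega_i/w\}$ if $\eta\le2$, and $\mathcal Z_1=\{0\}$ otherwise. Let $\Pi$ be the orthogonal projection in $L^2(\nu)$ onto $\operatorname{span}\{1\}\oplus\mathcal Z_1$ in regime A, and onto $\operatorname{span}\{1,1/w\}\oplus\mathcal Z_1$ in regime B. Put
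$$Q(h)=\mathcal E(h)+k\|h\|_w^2-4N\|h\|^2,\qquad\mathcal N(h)=\mathcal E(h)/N+\|h\|_w^2 .$$

**Lemma 7.** *For admissible $h$, $\ Q(h)/(N-2)\ge c\,\mathcal N(h)-C\|\Pi h\|^2$.*

*Proof.* With $\psi=wh$, integration by parts gives
$$Q(h)=\int|\nabla\psi|^2d\nu-2N\int\psi^2\,\frac{d\nu}w.$$
We need the spectrum of $-wL+2Nr\partial_r$ in $L^2(\nu/w)$. It is known [DM, BDMN], and we recall the computation.

Let $\eta_\ell\ge0$ solve $\eta_\ell(\eta_\ell+n-2)=\ell(\ell+d-2)/\alpha^2$. On harmonics of degree $\ell$, factor out $r^{\eta_\ell}$. The operator becomes $2N\eta_\ell+\mathcal L$, where $\mathcal L\ge0$ is the radial operator with $n$ replaced by $n+2\eta_\ell$.

Suppose $s:=D/2+1-\eta_\ell>0$. The essential spectrum of $\mathcal L$ is $[s^2,\infty)$. For $j<s/2$, the solution of $\mathcal L\chi=4j(s-j)\chi$ that is regular at $0$ is
$${}_2F_1\big(-j,\,j-s;\,\tfrac n2+\eta_\ell;\,-r^2\big).$$
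It is square integrable exactly when $j$ is a nonnegative integer. This gives three cases.

- If $\eta_\ell\ge2$, the spectrum is at least $4N$. This includes all $\ell\ge2$, because $2d/\alpha^2\ge2n$.
- If $\ell=1$ and $\eta\le2$, the lowest eigenvalue is $2N\eta\ge2N$, and it corresponds to $h\in\mathcal Z_1$. Since $s\ge(N-2)/2$, the rest of the spectrum is at least $2N+\min\{2s,s^2\}\ge(2+c)N$.
- If $\ell=0$, the first two eigenvalues are $0$ and $2N+k$. They correspond to $h=1/w$ and to another element of $\operatorname{span}\{1,1/w\}$. With $q=\min\{4,\frac N2+1\}$, the rest is at least $q(N+2-q)=2N+(q-2)(N-q)\ge(2+c)N$.

The component of $h$ along $1/w$ has squared $\|\cdot\|_w$-norm
$$\Big(\int h\,d\nu\Big)^2\Big/\int w^{-1}d\nu\le2\|\Pi h\|^2.$$
Since $\|\cdot\|\le\|\cdot\|_w$, in both regimes we get $Q(h)/N\ge c\|h-\Pi h\|^2-C\|\Pi h\|^2$.

It remains to pass to $\mathcal N$. We have $\mathcal E(h)\le Q(h)+4N\|h\|^2$. Integrating the divergence of $h^2w^{1-N}r\partial_r$ gives
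$$(D-2)\|h\|_w^2\le2(N-1)\|h\|^2+2\,\mathcal E(h)^{1/2}\|h\|_w .$$
Hence $\mathcal N(h)\le C\big(Q(h)/N+5\|h\|^2\big)$, and the lemma follows. ∎

## 5. A uniform local estimate

Let $\int f^{2p}d\mu=1$. Take $b=X[f]/Y[f]$ in regime B with $k>0$, and $b=1$ otherwise. Set
$$\Delta=\Delta(f)=b^{-k/D}E_b[f]-E_*=\begin{cases}E_1[f]-E_*&\text{in regime A},\\ E_*(J[f]-1)&\text{in regime B}.\end{cases}$$
For $f=g(1+h)$ and $K\in(0,\frac12]$, write
$$h_1=\max\{-K,\min\{h,K\}\},\qquad h_2=h-h_1,\qquad M=\int|h_2|^{2p}d\nu .$$

**Proposition 8.** *There are $\kappa_0$, $K$, $\varepsilon_0$ and $C$ with the following property. Let $u=1+h\ge0$ be admissible with $\int u^{2p}d\nu=1$. Put $f=gu$ and $\varrho=1-\int u\,d\nu$. If $\varrho,\Delta\le\varepsilon_0$, then $b^{k/D}\le C$ and*
$$\varrho+X[f-g]+\|h_1\|_w^2+M^{1-2/D}\le C\big(\Delta+\|\Pi h\|^2\big).$$

*Proof.* We decrease $\varepsilon_0$ finitely many times. First,
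$$\varrho=\int\Big(\frac{u^{2p}-1}{2p}-h\Big)d\nu\asymp\int\big(h^2+|h|^{2p}\big)d\nu.\tag{10}$$
In regime B we have $Y[f]\ge(1-\varrho)^{p+1}/\bar w\ge c$, $J[f]\le2$ and $k\le n$. Therefore $X[f]\le C$ and $b^{k/D}=X[f]/J[f]\le C$.

**Step 1: splitting.** Put $u_1=1+h_1$, $f_2=gh_2$ and $\varphi=u_1^{p+1}+(p+1)u_1h_2$. Then
$$u^{p+1}\ge\varphi+|h_2|^{p+1}.$$
To check this, differentiate in $|h_2|$. For $h_2>0$ use $(u_1+h_2)^p\ge u_1+h_2^p$. For $h_2<0$ use $(u_1-|h_2|)^p+|h_2|^p\le u_1$.

Define
$$X'=X[f]-X[f_2],\qquad Y'=\frac1{\bar w}\int w\varphi\,d\nu\le Y[f]-Y[f_2],$$
$$\sigma=\min\Big\{\frac{E_b[f_2]}{E_*b^{k/D}},\ \frac12\Big\},\qquad z=1+\frac\Delta{E_*}-\sigma .$$
By (3) and (10), $\sigma\ge M^{1-2/D}$. By the definition of $\Delta$,
$$nX'+kbY'\le Db^{k/D}z.\tag{11}$$
Set $W=\frac{E_*}D(nX'+kY'-Dz)$. If $b=1$, then $W\le0$.

For $q>2$ let $\Psi_q(u)=\frac2q(u^q-1)-(u^2-1)$. This function decreases on $[0,1]$ and increases on $[1,\infty)$. Also $\Psi_q(1+t)=(q-2)t^2(1+O(|t|))$ for $|t|\le\frac12$. Put
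$$R=\int\big(h_2^2+\Psi_{2p}(u)-\Psi_{2p}(u_1)\big)d\nu\in[0,2\varrho].$$
Use (5), the identity $\mathcal E(h)=\mathcal E(h_1)+\mathcal E(h_2)$, and the mass constraint in the form $\int(u^2-1)d\nu=-\int\Psi_{2p}(u)d\nu$. We obtain the exact identity
$$W+\Delta=\frac{\mathcal E(h_1)}{N-2}+\frac k2\int w\Psi_{p+1}(u_1)d\nu-N\int\Psi_{2p}(u_1)d\nu+E_*\sigma-NR.\tag{12}$$
The first three terms on the right sum to at least $Q(h_1)/(N-2)-CK\|h_1\|_w^2$.

**Step 2: the large part.** Let $\Omega=\{|h|>K\}$ and $V=\max\{u,1\}$. By (10),
$$M\le\mu_0:=\int_\Omega V^{2p}d\nu\le C_K\varrho .$$
Since $N|\Psi_{2p}'(u_1)|\le CK$, Taylor's formula gives
$$NR\le CK\int|h_2|\,d\nu+N(2p-1)\int V^{2p-2}h_2^2\,d\nu .$$
The first term is at most $K^3\nu(\Omega)+C\|h_2\|^2/K$, and $K^2\nu(\Omega)\le\|h_1\|^2$.

Fix $\Lambda\ge1$. Since $2p-1\le1+C/N$, we have $2p-1+(C/K+\Lambda)/N\le C_1^{2/N}$, where $C_1$ depends only on $p_0$, $K$ and $\Lambda$. Hölder's and Young's inequalities give
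$$\begin{aligned}NR+\Lambda\|h_2\|^2-K\|h_1\|^2&\le NM^{1-2/N}(C_1\mu_0)^{2/N}\\&\le(N-2)M\mu_0^{-2/D}+2C_1\mu_0^{1+(N-2)/D}\\&\le(N-2)M^{1-2/D}+C_2\,\varrho^{1+1/(2p)},\end{aligned}$$
where $C_2$ has the same dependence as $C_1$. Define
$$T=E_*\sigma-NR+K\|h_1\|^2+C_2\,\varrho^{1+1/(2p)}.$$
Since $E_*\ge N-1$, we have shown that
$$T\ \ge\ \sigma+(N-2)(\sigma-M^{1-2/D})+\Lambda\|h_2\|^2.\tag{13}$$

**Step 3: absorption.** Let $\Xi=\mathcal N(h_1)+T$. By (10) and (13), $\varrho\le C\Xi$. Lemma 7 and (12) give
$$W+\Delta+C\|\Pi h\|^2\ge(c-CK)\mathcal N(h_1)-C\|h_2\|^2+T-C_2\,\varrho^{1+1/(2p)},$$
with $c$ and $C$ independent of $K$ and $\Lambda$. Fix $K$ small, then $\Lambda$ large, then $\varepsilon_0$ small. We get
$$c\,\Xi\le W+\Delta+C\|\Pi h\|^2,\qquad|E_*\sigma-NR|\le C\,\Xi.\tag{14}$$

**Step 4: the term $W$ in regime B.** We claim that
$$W\le C\frac kN(\Xi+\Delta).\tag{15}$$

The Beta law gives $\int w^{1+1/(2p)}d\nu\le C$. Since $\varphi\ge1-Ch_-$ and $h_-\le1$, Hölder's inequality gives $Y'\ge1-C\varrho^{1/(2p+1)}\ge\frac12$. Put $t=z/Y'>0$. By (11),
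$$\begin{aligned}nX'+kY'-Dz&\le\sup_{b>0}\big(Dz(b^{k/D}-1)-k(b-1)Y'\big)\\&=Y'(nt^{D/n}-Dt+k)\le kY'(t-1)^2 .\end{aligned}$$
The last step is AM–GM, using $1\le D/n\le2$. Hence $W\le2k(Y'-z)^2$.

With $\vartheta=w/\bar w-1$, write
$$Y'-z=\int\vartheta(\varphi-1)\,d\nu+\Big[\int(\varphi-1)\,d\nu+\sigma-\frac\Delta{E_*}\Big].$$
The mass constraint gives
$$\int(\varphi-1)\,d\nu=\frac{p+1}2\Big(\int(\Psi_{p+1}-\Psi_{2p})(u_1)\,d\nu-R\Big)=-R+O(\varrho/N).$$
By (14) and $|E_*-N|\le1$, the bracket is $O((\Xi+\Delta)/N)$. It is also $O(1)$, so its square is $O((\Xi+\Delta)/N)$.

Since $|\varphi-1|\le C|h|$, it remains to show that $\big(\int|\vartheta h|\,d\nu\big)^2\le C\Xi/N$. If $N\ge5$, this follows from
$$\|\vartheta\|^2=\frac n{(N-1)(D-4)}\le \frac CN.$$
If $N<5$, use $|\vartheta|\le w$ and $|h|\le|h_1|(1+u)/K$. These give $\int|\vartheta h|\,d\nu\le C\|h_1\|_w\|1+u\|_w$. By Hardy's inequality,
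$$\|u\|_w^2=\int\frac{f^2}w\,d\mu\le\frac4{(n-2)^2}\int|\nabla f|^2d\mu\le C.$$
This proves (15).

The constants used so far in regime B do not depend on $\kappa_0$. Fix $\kappa_0$ small enough to absorb (15) in (14). In both regimes we then have
$$\Xi\le C(\Delta+\|\Pi h\|^2).$$

**Step 5: the gradient.** Now $\sigma\le\Xi\le C\varepsilon_0<\frac12$, so the minimum defining $\sigma$ equals its first argument. By (4) and (13),
$$X[f_2]\le C\frac Dn\Big(\sigma-M^{1-2/D}+\frac nDM^{1-2/D}\Big)\le C\,\Xi .$$
By (5) and $N-\frac k2w\le n$, we also have $X[gh_1]\le C\mathcal N(h_1)$. Thus $X[f-g]\le C\Xi$. The other three terms in the statement are already bounded by $C\Xi$. ∎

## 6. Proof of the stability inequality

Let $\mathcal O$ be the orbit of $g$ under translations (in the unweighted case only) and mass-preserving dilations (in regime B only). These transformations preserve $\Delta$. For $f\ge0$ with $\int f^{2p}d\mu=1$, put
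$$\varrho(f)=1-\max_{\tilde g\in\mathcal O}\int f\,\tilde g^{\,2p-1}d\mu\in[0,1].$$
The maximum exists because $\tilde g^{2p-1}$ tends weakly to $0$ as the parameters leave compact sets. The function $\varrho$ is continuous on $L^{2p}$.

**Proposition 9.** *(a) At every time along a regular solution, $f=v^{1/(2p)}$ satisfies $\lambda\,\varrho(f)\le C\Delta(f)$.*

*(b) For every regular datum, $\tau\,\varrho(f)^2\le C\Delta(f)$.*

*Proof.* In (b) we may assume $n>d$. Replacing $\alpha$ by $\alpha_{FS}$ decreases $\Delta$, and changes neither $\varrho$ nor the class of regular data. So in (b) we assume $\eta=1$, and prove the bound at every time.

**Reduction to a neighbourhood.** It suffices to prove both statements when $\varrho,\Delta\le\varepsilon_1$, for a small constant $\varepsilon_1\le\varepsilon_0$. They are trivial if $\Delta>\varepsilon_1$.

If $\varrho>\varepsilon_1$, continue the flow. Since $v(t)\to B$ in $L^1$, we reach a time at which $\varrho=\varepsilon_1$, and $\Delta$ has not increased, by (8). The original $\Delta$ is therefore at least $c\lambda\varepsilon_1$ in (a), and at least $c\tau\varepsilon_1^2$ in (b). This suffices because $\varrho\le1$.

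Now transform $f$ so that the maximum is attained at $g$, and write $f=g(1+h)$. By Lemma 4, $h$ is admissible. We have $\int h\,d\nu=-\varrho$. Differentiating along $\mathcal O$ gives, in $L^2(\nu)$,

- $h\perp(y-\frac n{2N})$ in regime B;
- $h\perp\mathcal Z_1$ in the unweighted case.

Thus $\|\Pi h\|^2=\varrho^2+a^2$, where $a$ is the norm of the projection of $h$ onto $\mathcal Z_1$. For small $\varepsilon_1$, Proposition 8 gives
$$\varrho\le C(\Delta+a^2).\tag{16}$$

**Proof of (a).** We have $a=0$ unless we are in the weighted case with $\eta\le2$. In that case apply (3) with $\alpha_{FS}$ in place of $\alpha$, and subtract:
$$(\alpha^{-2}-\alpha_{FS}^{-2})\int\frac{w^2}{r^2}|\nabla_\omega h|^2d\nu\le(N-2)\,b^{k/D}\Delta .$$
Here $(d-1)(\alpha^{-2}-\alpha_{FS}^{-2})=(\eta-1)(\eta+n-1)\ge\lambda n$. Let $\bar h$ be the spherical mean of $h$. Poincaré's inequality on the sphere gives
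$$\lambda n\int\frac{w^2}{r^2}(h-\bar h)^2d\nu\le CN\Delta.$$
For a unit vector $\phi\in\mathcal Z_1$,
$$\int\frac{r^2}{w^2}\phi^2d\nu\le\int y\,\phi^2d\nu=\frac{n/2+\eta}{N+2}\le\frac{2n}N.$$
By Cauchy–Schwarz, $\lambda a^2\le C\Delta$. Now (16) proves (a).

**Proof of (b).** By (16) we may assume $a\ge c\sqrt\varrho$. We show that this angular component survives for a definite time, during which the flow must dissipate.

After a rotation, $a=\int h\phi\,d\nu$, where $\phi=\ell\,r\omega_1/w$ and $\|\phi\|=1$. The Beta law gives
$$\ell^2\asymp dN/n,\qquad\|y\|\le n/N,\qquad\int\phi^4d\nu\le C .$$
We have $L(r\omega_1)=0$ and $n/d\le\alpha^{-2}\le2n/d$. Hence
$$|r\phi_r|\le|\phi|,\qquad w|L\phi|\le CN|\phi|,\qquad w|\nabla\phi|^2\le CN.$$

Let $\chi=H\tanh(\phi/H)$, so that $\|\phi-\chi\|\le C/H$. Fix the constant $H$ so large that $\int h\chi\,d\nu\ge a/2$. Then $|\chi|+|r\chi_r|+w|L\chi|/N\le C$.

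Restart (2) from $v(0)=f^{2p}$. By the dilation invariance of (7), this is again part of a regular solution. By (10) and the $L^1$ contraction, $\|v(t)-B\|_{L^1}\le C\sqrt\varrho$.

Put $Z(t)=\int v(t)\chi\,d\mu$. Since $\chi$ is odd, (10) gives
$$Z(0)=2p\int h\chi\,d\nu+O(\varrho)\ge c\sqrt\varrho.$$
Since $B$ is stationary and $|v^m-B^m|\le w|v-B|$,
$$|Z'|=\Big|\frac1{N-1}\int(v^m-B^m)L\chi\,d\mu-2\int(v-B)\,r\chi_r\,d\mu\Big|\le C\sqrt\varrho .$$
Therefore $Z\ge c\sqrt\varrho$ on $[0,t_0]$, for a constant $t_0\in(0,1]$.

By (6), the solution with datum $2B$ stays below $8B$ for $t\le1$. Hence
$$\int(v(t)-8B)_+d\mu\le\int(v(0)-2B)_+d\mu\le C\varrho.$$
Put $\xi=\min\{v(t)/B,8\}$. For small $\varepsilon_1$ it follows that $\int\xi\chi\,d\nu\ge c\sqrt\varrho$ on $[0,t_0]$.

On each sphere, $\chi$ has mean zero and normalized $L^2$ norm at most $\ell r/(w\sqrt d)$. Poincaré's inequality on the sphere, followed by Hölder's inequality, gives
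$$c\sqrt\varrho\le\frac{\ell\,\|y\|}{\sqrt{d(d-1)}}\Big(\int\frac{|\nabla_\omega\xi|^4}{r^4}d\nu\Big)^{1/4}\le C\Big(\frac{n^2}{d^2N^2}\int\frac{|\nabla_\omega\xi|^4}{r^4}d\nu\Big)^{1/4}.$$
On $\{v<8B\}$,
$$v^m\frac{|\nabla_\omega P|^4}{P^2}=N^{-4}Bw^3\xi^{-3-3/N}|\nabla_\omega\xi|^4\ge cN^{-4}B|\nabla_\omega\xi|^4 .$$
Lemma 5 and $\alpha^{-2}\ge n/d$ now give $\mathcal K[v(t)]\ge c\tau\varrho^2$ on $[0,t_0]$.

In regime B, along this solution we have $1\le J\le2$ and $Y\ge(1-\|v(t)-B\|_{L^1})/\bar w\ge c$, so $X\le C$. In either regime, integrating (8) over $[0,t_0]$ gives $\Delta\ge c\tau\varrho^2$. ∎

**Proof of the lower bound in Theorem 1.** Take $\kappa=\kappa_0$ in regime A, so that all constants depend only on $p_0$.

Let $f^{2p}$ be a regular datum. In regime A, first dilate it so that $X=Y$. In both regimes we then have $\Delta=E_*(J-1)$.

Transform $f$ so that the maximum defining $\varrho$ is attained at $g$. Since $\mathcal M$ contains all multiples of $g$, $\operatorname{dist}(f)$ is at most the sine of the angle between $\nabla f$ and $\nabla g$. Thus $\operatorname{dist}(f)^2\le X[f-g]$. Proposition 8 and (10) give
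$$\operatorname{dist}(f)^2\le C(\Delta+\varrho).$$
This bound is trivial if $\Delta$ or $\varrho$ exceeds $\varepsilon_0$. By Proposition 9,
$$\lambda\operatorname{dist}(f)^2+\tau\operatorname{dist}(f)^4\le CN\,(J[f]-1).\tag{17}$$
By density, (17) holds for all $0\le f\in\mathcal H$ with $\int f^{2p}d\mu=1$.

Now let $f$ change sign, with $\int|f|^{2p}d\mu=1$, and put $\varepsilon=J[f]-1$. After a dilation and a change of sign, $E_1[f]=E_*(1+\varepsilon)$ and $M_-:=\int f_-^{2p}d\mu\le\frac12$. Applying (3) to $f_+$ and $f_-$ gives
$$\varepsilon\ge M_-^{1-2/D}-M_-\ge\frac{M_-^{1-2/D}}D,\qquad\frac{E_1[f_-]}{E_*}\le\varepsilon+M_-^{1-2/D}.$$
By (4), $X[f_-]\le3D\varepsilon$. Since $X[f]\ge1$,
$$\operatorname{dist}(f)\le\operatorname{dist}(|f|)+2\sqrt{3D\varepsilon}.$$
So (17) holds for $f$ as well. Finally, $\delta\ge c\min\{J-1,1\}$ and $1/N=(p-1)/(2p)$. ∎

## 7. Proof of Theorem 3

We work in regime A, with $\kappa$ the given lower bound for $k/N$. Here $\mathcal O=\{g\}$.

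**An improved entropy inequality.** Let $v=Bu^{2p}$ be a regular solution at some time, and let $A=A[v]$. If $0\le\tilde v\le v$ has mass at most $M\le1$, then
$$\int w\tilde v\,d\mu\le M+\int_0^\infty2R\min\{M,AR^{-D}\}\,dR\le C(1+A^{2/D})M^{1-2/D}.\tag{18}$$
Since $N>2$, comparing derivatives shows that $\xi-1-(\xi^m-1)/m\le(\sqrt\xi-1)^2$ for $\xi\geq0$. Hence
$$\mathcal F[v]\le\int w(u^p-1)^2d\nu .$$

Suppose that $\varrho,\Delta\le\varepsilon_0$. We have $(u^p-1)^2\le C\big(h_1^2+(h_2)_+^{2p}\big)$. Apply (18) to $\tilde v=B(h_2)_+^{2p}$, and then Propositions 8 and 9(a):
$$\mathcal F[v]\le C(1+A^{2/D})(\Delta+\varrho)\le C(1+A^{2/D})\,\Delta/\lambda .$$
Otherwise $\Delta\ge c\lambda$, by Proposition 9(a), and the same conclusion follows from (18) with $\tilde v=v$. By (9),
$$\mathcal I[v]-4\mathcal F[v]\ge\frac{c\,\lambda}{N(1+A[v]^{2/D})}\,\mathcal F[v].\tag{19}$$

**Propagation of the tail bound.** We use the test function method of Herrero and Pierre [HP]. The function $\Phi=y^N$ satisfies $L\Phi\le6N^2\Phi^mw^{-2}$. Put
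$$R(t)=R_0e^{-2t},\qquad Z(t)=\int v(t)\,\Phi\big(r/R(t)\big)\,d\mu.$$
The drift in (2) cancels the time derivative of the test function. Hölder's inequality and $\int w^{-2N}d\mu\le1$ then give
$$(Z^{1/N})'\le12\,R(t)^{-D/N}.$$
Since $\Phi\le\min\{1,r^{2N}\}$, we have $Z(0)\le\frac{2N}nA[v_0]R_0^{-D}$. Integrating,
$$Z(t)^{1/N}\le\big(2A[v_0]^{1/N}+6\big)R(t)^{-D/N}.$$
Now $\Phi\ge2^{-N}$ for $r\ge1$, and $R_0$ is arbitrary. Therefore
$$A[v(t)]^{1/N}\le4A[v_0]^{1/N}+12,\qquad\text{so}\qquad A[v(t)]^{2/D}\le C\big(1+A[v_0]^{2/D}\big).$$

**Conclusion.** This bound, (19) and $\mathcal F'=-\mathcal I$ prove both inequalities for regular data. The functional $\mathcal F$ is continuous on $L^1_+(w\,d\mu)$, because
$$\int|v-\tilde v|^md\mu\le\bar w^{1/N}\Big(\int w|v-\tilde v|\,d\mu\Big)^m.$$
The general case follows from the approximation in Section 2, the $L^1$ contraction and Fatou's lemma.

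If $p=p_\star$, take for $v_0\ne B$ a mass-preserving dilate of $B$. Then $A[v_0]<\infty$, and the solution remains such a dilate, by (6). Since $k=0$, we have $E_1=E_*$ at all times. By (9), $\mathcal F[v(t)]=e^{-4t}\mathcal F[v_0]>0$. ∎

## 8. Optimality in Theorem 1

Let $h$ be admissible with $\int h\,d\nu=0$, and let $f_\varepsilon=g(1+\varepsilon h)$. After normalizing the mass, $\delta\le(E_1-E_*)/(2N)$. Expanding (12) with $b=1$ and $h_2=0$ gives
$$\delta(f_\varepsilon)\le\frac{p-1}{4N}\,Q(h)\,\varepsilon^2+O(\varepsilon^3).\tag{20}$$

**A radial perturbation.** Let $h(y)$ be the monic orthogonal polynomial of degree $2$ for $\mathrm{Beta}(a,b)$, where now $a=n/2$ and $b=D/2$. The Jacobi equation gives $\mathcal E(h)=8(N+1)\|h\|^2$. Integrating the derivative of $y^a(1-y)^{b-1}h^2$ gives $\|h\|_w^2=\frac{N+3}{b-1}\|h\|^2$. Since $k\le D-2$,
$$Q(h)\le(6N+14)\|h\|^2\le13N\|h\|^2 .$$

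We have $\nabla(gh)=\tilde h(y)\nabla g$, where $\tilde h$ is quadratic with leading coefficient $\frac{N+2}{N-2}$. The radial tangent directions to $\mathcal M$ correspond in the same way to affine functions of $y$. Under the normalized measure $|\nabla g|^2d\mu$, the law of $y$ is $\mathrm{Beta}(a+1,b-1)$.

The monic orthogonal quadratic for $\mathrm{Beta}(a,b)$ has squared norm $\frac{2(a)_2(b)_2}{(a+b)_4(a+b+1)_2}$. Therefore
$$\lim_{\varepsilon\to0}\frac{\operatorname{dist}(f_\varepsilon)^2}{\varepsilon^2}=\Big(\frac{N+2}{N-2}\Big)^2\frac{(a+2)(b-1)}{a(b+1)}\|h\|^2\ge\|h\|^2 .$$
By (20), $\inf\delta/\operatorname{dist}^2\le\frac{13}4(p-1)$. This covers all cases with $\lambda=1$.

**An angular perturbation.** In the weighted case with $\eta\le2$, take $h=r^\eta\omega_1/w$. Then $Q(h)=2N\lambda\|h\|_w^2$. Hardy's inequality on first harmonics gives
$$\int|\nabla(gh)|^2d\mu\ge\big(\eta+\tfrac n2-1\big)^2\int\frac{wh^2}y\,d\nu=N\big(\eta+\tfrac n2-1\big)\|h\|_w^2 .$$
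Also $\int|\nabla g|^2d\mu\le nN$, and all elements of $\mathcal M$ are radial. Hence
$$\operatorname{dist}(f_\varepsilon)^2\ge\big(\tfrac12+o(1)\big)\varepsilon^2\|h\|_w^2.$$
By (20), $\inf\delta/\operatorname{dist}^2\le(p-1)\lambda$.

If $\eta=1$, then $Q(h)=0$. The function $\varepsilon\mapsto\delta(f_\varepsilon)$ is smooth near $0$, nonnegative and even, so it is $O(\varepsilon^4)$. Thus the power $4$ cannot be lowered. This completes the proof of Theorem 1. ∎
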